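\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title[Evans--Krylov estimates for kernels of arbitrary orders]{Evans--Krylov and Schauder type estimates for nonlocal fully nonlinear equations with rough kernels of arbitrary orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp Evans--Krylov type estimate for viscosity solutions of concave nonlocal equations whose rough kernels are comparable to an arbitrary radially nonincreasing L\'evy density. No scaling condition is imposed, so the order may vary freely between $0$ and $2$, and the constants depend only on the dimension and the ellipticity constants. The estimate includes integer orders of differentiability and merely bounded data. Solutions are classical under a Dini condition adapted to the kernel. We also show that concavity cannot be removed: for every order $\sigma\in(1,2)$ there is an Isaacs equation with a nonclassical solution, already in dimension one.
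\end{abstract}

\maketitle

\section{Introduction}

We study the interior regularity of solutions to concave nonlocal fully nonlinear elliptic equations with rough kernels. The kernels are comparable to a radially nonincreasing L\'evy density, about which nothing else is assumed. We obtain the optimal gain of regularity at every scale, with constants that do not depend on this density.

Such equations arise in the control of jump processes. Many of these processes have no power-like scaling. Geometric stable processes have order zero, compound Poisson processes have integrable kernels, and tempered or truncated processes look like Brownian motion at large scales. All of them are covered below.

For a fixed order $\sigma\in(0,2)$, the nonlocal Evans--Krylov theorem is due to Caffarelli and Silvestre \cite{CS11}. Schauder estimates were proved by Jin and Xiong \cite{JX} and by Serra \cite{Ser}, who allowed rough kernels. Dong and Zhang \cite{DZ} treated Dini data and nonsymmetric kernels. See \cite{FR} for an account of this theory. For linear operators of variable orders we refer to \cite{BK,Kuh}.

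The closest result to ours is that of Kim and Lee \cite[Theorem 1.1]{KL}. They consider kernels comparable to $|y|^{-n}\varphi(|y|)^{-1}$, where $\varphi$ comes from a Bernstein function and has weak scaling with exponents $0<\sigma_1\le\sigma_2<2$. They prove an a priori $C^{\varphi\psi}$ estimate for data in $C^\psi$. The modulus $\psi$ must have a positive lower index, the range of orders of $\varphi\psi$ must avoid the integers, and the admissible $\psi$ depend on the scaling constants. For further kernels of variable, small or zero order, estimates of Krylov--Safonov type are available \cite{KM,KL20,Kit,KSS}, but we know of no Evans--Krylov theorem beyond weak scaling.

\subsection{Nonlocal operators of arbitrary orders}

Throughout, $k\colon\Rn\setminus\{0\}\to[0,\infty)$ is radial, nonincreasing, not identically zero, and satisfies $\int\min\{1,|y|^2\}k\,dy<\infty$. Its scale function (see \cite{Pru}) and its order at scale $r$ are
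\[
h(r)=\int_\Rn\min\Big\{1,\frac{|y|^2}{r^2}\Big\}k(y)\,dy,\qquad \sigma(r)=-\frac{rh'(r)}{h(r)}\in(0,2].
\]
For $k=(2-\sigma)|y|^{-n-\sigma}$ we have $h(r)=c_nr^{-\sigma}/\sigma$ and $\sigma(r)=\sigma$.

Let $X$ be the space of even functions in $L^1(k\,dy)$, with norm $\|\cdot\|$. We write $\delta u(x)$ for the function
\[
y\mapsto\delta u(x,y)=u(x+y)+u(x-y)-2u(x),
\]
which plays the role of the Hessian. Fix $0<\lambda\le\Lambda$ and set
\[
\M^+(g)=\Lambda\|g_+\|-\lambda\|g_-\|,\qquad \M^-(g)=\lambda\|g_+\|-\Lambda\|g_-\|,\qquad M^\pm u(x)=\M^\pm(\delta u(x)).
\]
A continuous function $F\colon\Omega\times X\to\mathbb R$ is \emph{elliptic} if
\[
\M^-(g-g')\le F(x,g)-F(x,g')\le\M^+(g-g'),
\]
and \emph{concave} if it is concave in $g$. We consider the equation
\begin{equation}\label{eq}
F(x,\delta u(x))=0 .
\end{equation}
The main example is the Bellman equation $\inf_a\big(\int\delta u(x,y)K_a(y)\,dy+c_a(x)\big)=0$ with measurable kernels $\lambda k\le K_a\le\Lambda k$. The equations $\mathcal Iu=f$ of \cite[Theorem 1.1]{KL} are also included. Indeed, translation invariance and ellipticity make $\mathcal Iu(x)$ a Lipschitz function of $\delta u(x)$, and this function extends to $X$ by density.

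For a positive function $\psi$ on $(0,\infty)$, let
\[
[u]_\psi=\sup_{x\ne x'\in\Rn}\frac{|u(x)-u(x')|}{\psi(|x-x'|)},\qquad
[F]_\psi=\sup_{x\ne x'\in\Omega,\ g\in X}\frac{|F(x,g)-F(x',g)|}{\psi(|x-x'|)}.
\]
We write $[\,\cdot\,]_\alpha$ when $\psi(r)=r^\alpha$, also for $X$-valued functions. We set $\Delta_eu=u(\cdot+e)-u$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$.

\subsection{Main results}

\begin{theorem}\label{thm:EK}
There are universal constants $\bar\alpha\in(0,1)$ and $C$ with the following property. Let $\psi>0$ be nondecreasing, with $r^{-\bar\alpha}\psi(r)$ nonincreasing. Let $F$ be concave and elliptic, and let $u\in C_b(\Rn)$ be a viscosity solution of \eqref{eq} in $B_1$. Then, for all $x\in B_1$ and $e\ne0$,
\begin{equation}\label{main}
|\Delta_e^3u(x)|\le C\big(h(1-|x|)[u]_\psi+[F]_\psi\big)\frac{\psi(|e|)}{h(|e|)}.
\end{equation}
\end{theorem}

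Neither $\bar\alpha$ nor $C$ depends on $k$ or $\psi$, and $\psi\equiv1$ is allowed. In the setting of \cite{KL} we have $h\asymp1/\varphi$, and \eqref{main} places $u$ in the Zygmund class with modulus $\varphi\psi$. This gives the $C^{\varphi\psi}$ estimate when the orders of $\varphi\psi$ avoid the integers (see the end of Section \ref{sec:EK}). Thus the scaling, Bernstein and non-integer conditions, the lower index of $\psi$, and the a priori regularity of $u$ are all unnecessary. The rate $\psi/h$ is attained for every $k$ and $\psi$ and at every scale (Section \ref{sec:ex}).

The next result gives classical solutions. Set
\[
\D(r)=\psi(r)+\int_0^r\psi(t)\,\sigma(t)\,\frac{dt}{t}.
\]

\begin{theorem}\label{thm:Dini}
In Theorem \ref{thm:EK}, suppose that $\N:=h(1)[u]_\psi+[F]_\psi<\infty$ and $\D(0+)=0$. Then $\delta u\in C(B_1;X)$, the equation holds pointwise, and
\begin{equation}\label{dini}
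\|\delta u(x)-\delta u(x')\|\le C\N\D(|x-x'|)\quad\text{for }x,x'\in B_{1/2},
\end{equation}
with $C$ universal.
\end{theorem}

For a fixed order, $\D(0+)=0$ is the Dini condition. For order zero it is weaker. If $k=|y|^{-n}\chi_{B_1}$, then $\psi(r)\asymp|\log r|^{-\eps}$ near $0$ suffices for any $\eps>0$.

Kernels depending on $x$ are covered by the following a priori estimate.

\begin{theorem}\label{thm:Sch}
Let $\psi$ be as in Theorem \ref{thm:EK}, with $\D(0+)=0$. Let $F$ be concave and elliptic, with
\[
|F(x,g)-F(x',g)|\le\psi(|x-x'|)(C_0+A_0\|g\|).
\]
Suppose that $u\in C_b(\Rn)$ solves \eqref{eq} pointwise in $B_1$ and $\delta u\in C(B_1;X)$. Put $\N=h(1)(\|u\|_\infty+[u]_\psi)+C_0$. Then in $B_{1/2}$ we have $\|\delta u\|\le C\N$, $|\Delta_e^3u|\le C\N\psi(|e|)/h(|e|)$ and \eqref{dini}, where $C$ depends only on $n,\lambda,\Lambda,A_0$ and $\D$.
\end{theorem}

It is natural to ask whether nonlocality makes concavity superfluous. It does not.

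\begin{theorem}\label{thm:ex}
Let $n\ge1$, $1<\beta<\sigma<2$ and $k=|y|^{-n-\sigma}$. For $\lambda=1$ and some $\Lambda$, there are an elliptic $F$ independent of $x$, with $F(0)=0$, and a bounded viscosity solution $u\in C^{1,\beta-1}(\Rn)$ of $F(\delta u)=0$ in $B_1$ such that $u\notin C^{1,\gamma}(B_{1/2})$ for every $\gamma>\beta-1$.
\end{theorem}

Hence the $C^{1,\gamma}$ theory of \cite{CS09,Kri} cannot be improved by an exponent independent of the ellipticity. Nonclassical solutions of second order equations were found by Nadirashvili and Vl\u{a}du\c{t} \cite{NV} in high dimensions. We are not aware of an earlier example for a fixed order $\sigma<2$.

The other hypotheses also have a reason. The seminorm $[u]_\psi$ cannot be replaced by $\|u\|_\infty$ \cite{Ser,KL}, and the monotonicity of $k$ cannot simply be dropped (Section \ref{sec:ex}). For second order equations the Evans--Krylov exponent degenerates with the ellipticity \cite{Fer}. We do not treat nonsymmetric kernels, singular L\'evy measures, or merely bounded solutions with regular kernels as in \cite[Theorem 1.3]{KL}.

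The proofs in \cite{Ser,KL} use a blow-up and a Liouville theorem. Without scaling, blow-up limits leave the class of equations, so we argue directly. From \cite{CS11} we take two facts: averages of translates of $u$ produce subsolutions, and the positive and negative parts of $\delta u(x)-\delta u(x')$ are comparable. We combine them with a dichotomy. Either the order is small at some scale, and the long jumps give a mean value inequality, or it stays bounded below over many scales, and a weak Harnack inequality applies. This yields a global estimate for one H\"older exponent. General moduli and viscosity solutions are then reached by an iteration of Campanato type, an approach also used in \cite{DZ}.

Section \ref{sec:pre} contains the mean value inequalities and Section \ref{sec:glob} the global estimate. Theorems \ref{thm:EK} and \ref{thm:Dini} are proved in Section \ref{sec:EK}, Theorem \ref{thm:Sch} in Section \ref{sec:Sch}, and Theorem \ref{thm:ex} in Section \ref{sec:ex}. The weak Harnack inequality is proved in the appendix.

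\section{Preliminaries}\label{sec:pre}

Unless stated otherwise, $C$ and $c$ denote positive universal constants.

\subsection{Scale function and viscosity solutions}

Let $h_0(r)=r^{-2}\int_{B_r}|y|^2k\,dy$. Then $h(r)=h_0(r)+\int_{\Rn\setminus B_r}k$ and $\sigma=2h_0/h$. Moreover, $h(\infty)=0$ and
\begin{gather}
h(R)\le h(r)\le (R/r)^2h(R)\quad\text{for }r\le R,\label{h}\\
\|\delta\phi(x)\|\le Ch(r)\big(\|\phi\|_\infty+r^2\|D^2\phi\|_{L^\infty(B_r(x))}\big).\label{test}
\end{gather}
We use these bounds without comment. Replacing $u,k,\psi$ by $u(x_0+\rho\,\cdot)$, $\rho^nk(\rho\,\cdot)$, $\psi(\rho\,\cdot)$ preserves our class of equations, and turns $h,\sigma,\D$ into $h(\rho\,\cdot),\sigma(\rho\,\cdot),\D(\rho\,\cdot)$.

We fix a smooth $\phi_0\colon\Rn\to[0,1]$ equal to $0$ in $B_{1/4}$ and to $1$ outside $B_{1/2}$. We also fix an even mollifier $0\le\zeta\in C_c^\infty(B_1)$ and put $\zeta_r=r^{-n}\zeta(\cdot/r)$.

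Viscosity inequalities are understood as in \cite{CS09}: a test function is a $C^2$ function touching $u$ in a neighborhood of $x$, extended by $u$ outside. We need two facts from \cite[Sections 3 and 5]{CS09}, for functions in $C_b(\Rn)$.
\begin{itemize}
\item[(V1)] If a subsolution is touched from above at $x$ by a $C^2$ function, then $\delta u(x)\in X$ and the inequality holds at $x$ pointwise. The same holds for supersolutions touched from below.
\item[(V2)] If $F$ is elliptic and independent of $x$, and $F(\delta u)\ge a$ and $F(\delta v)\le b$ in an open set for constants $a,b$, then $M^+(u-v)\ge a-b$ there.
\end{itemize}
Their proofs use only ellipticity and the integrability of $\min\{1,|y|^2\}k$. For (V1), shrink the neighborhood and use monotone convergence. For (V2), apply (V1) to the sup- and inf-convolutions and pass to the limit. By monotonicity, pointwise inequalities imply viscosity inequalities.

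\subsection{Mean value inequalities}

The first lemma uses a single jump, in the spirit of \cite{Sil}. Let $k_\rho=\min\{k,k(\rho)\}$, so that $\int k_\rho\le Ch(\rho)$.

\begin{lemma}\label{lem:jump}
Let $0\le v\in C_b(\Rn)$ satisfy $M^-v\le A$ in $B_{2\rho}$, and let $m>\inf_{B_\rho}v$. Then there is $x\in B_{2\rho}$ with $\int v(x+y)k_\rho(y)\,dy\le C(A+mh(\rho))$.
\end{lemma}

\begin{proof}
Let $\phi=m(1-\phi_0(\cdot/4\rho))$. The function $v-\phi$ has a negative minimum at some $x\in B_{2\rho}$. Put $w=v-\phi-\min(v-\phi)\ge0$. By (V1), $2\lambda\int w(x+y)k(y)\,dy\le A+Cmh(\rho)$. Since $v\le w+m$, the claim follows.
\end{proof}

\begin{theorem}[Weak Harnack inequality]\label{thm:WH}
Let $\kappa\in(0,1]$. There are $N=N(n)$, and $\gamma\in(0,1)$ and $C_\kappa$ depending only on $n,\lambda,\Lambda,\kappa$, such that the following holds. If $\sigma(r)\ge\kappa$, $A\ge0$, $0\le v\in C_b(\Rn)$ and $M^-v\le A$ in $B_{Nr}$, then
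\[
\Big(\fint_{B_r}v^\gamma\Big)^{1/\gamma}\le C_\kappa\Big(\inf_{B_r}v+\frac{A}{h(r)}\Big).
\]
\end{theorem}

The order is constrained only at the single scale $r$. The proof is in the appendix. The next two lemmas need no condition on the order at all.

\begin{lemma}\label{lem:M}
For $\eps\in(0,1)$ there is $C_\eps=C(n,\lambda,\Lambda,\eps)$ such that, if $v\in C_b(\Rn)$ and $M^+v\ge-A$ in $\Rn$ with $A\ge0$, then for all $r>0$
\[
\sup v\le\sup(v*\zeta_r)+\eps\|v\|_\infty+C_\eps A/h(r).
\]
\end{lemma}

\begin{proof}
Let $R=r/\eps$ and $w=\sup v-v$, so that $M^-w\le A$ and $\inf w=0$. We work in balls centered at points where $w$ is arbitrarily small.

If $\sigma(R)\ge1$, let $\pi=\chi_{B_R}/|B_R|$. Theorem \ref{thm:WH} and Young's inequality give
\begin{equation}\label{pi}
\inf(w*\pi)\le\eps\|v\|_\infty+C_\eps A/h(R).
\end{equation}
If $\sigma(R)<1$, then $\int k_R\ge h(R)/2$, and Lemma \ref{lem:jump} gives \eqref{pi} for $\pi=k_R/\int k_R$.

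In both cases $\pi$ is an average of normalized indicator functions of balls of radii at least $R$. Hence $\|\pi-\pi*\zeta_r\|_{L^1}\le C\eps$, and $\sup(v*\pi)\le\sup(v*\zeta_r)+C\eps\|v\|_\infty$. Since $h(R)\ge\eps^2h(r)$, the lemma follows after renaming $\eps$.
\end{proof}

\begin{lemma}\label{lem:M2}
Let $v\in C_b(\Rn)$ satisfy $M^+v\ge-A$ and $M^-v\le A$ in $B_d(x_0)$, where $A\ge0$ and $0<d\le\infty$. Then for all $r>0$
\[
|v(x_0)|\le C\Big(\|v*\zeta_r\|_\infty+\frac{A}{h(r)}+\Big(\frac{h(d)}{h(r)}\Big)^{1/2}\|v\|_\infty\Big).
\]
\end{lemma}

\begin{proof}
We may assume $r\le d<\infty$ and $v(x_0)\neq0$. Let $\phi=2\|v\|_\infty\phi_0((\cdot-x_0)/d)$ and $m=\max(|v|-\phi)\ge|v(x_0)|$. Changing the sign of $v$ if necessary, $m=\max(v-\phi)$. The function $\hat v=\max\{v-\phi,-m\}$ equals $-m$ outside $B_{d/2}(x_0)$. Therefore
\[
M^+\hat v\ge-A-Ch(d)\|v\|_\infty\ \text{ in }\Rn,\qquad \sup\hat v=\|\hat v\|_\infty=m.
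\]
From $|v|\le m+\phi$ we get $\hat v\le mv/(m+\phi)$, and then
\[
\hat v(x')\le\frac{m\,v(x')}{m+\phi(x)}+|\phi(x)-\phi(x')|\quad\text{for all }x,x'.
\]
Thus $\hat v*\zeta_r\le\|v*\zeta_r\|_\infty+C(r/d)\|v\|_\infty$. Apply Lemma \ref{lem:M} to $\hat v$ with $\eps=1/2$, and use $r/d\le(h(d)/h(r))^{1/2}\le1$.
\end{proof}

\subsection{Third differences}

Put $\xi_t=3\zeta_t-3\zeta_{2t}+\zeta_{3t}$ and $S_tu=u*\xi_t*\xi_t$. We have $u*\xi_t-u=\int\Delta^3_{ty}u\,\zeta(y)\,dy$ and $(S_t-S_{2t})u=u*(\xi_t-\xi_{2t})*(\xi_t+\xi_{2t})$. Hence
\begin{equation}\label{S}
\begin{split}
|u-S_tu|(x)&\le C\sup_{|e|\le t}\|\Delta_e^3u\|_{L^\infty(B_{6t}(x))},\\
|D^j(S_t-S_{2t})u|(x)&\le Ct^{-j}\sup_{|e|\le2t}\|\Delta_e^3u\|_{L^\infty(B_{6t}(x))},\qquad 0\le j\le3 .
\end{split}
\end{equation}

\begin{lemma}\label{lem:third}
Let $k$ be bounded, $\alpha\in(0,1/2]$ and $u\in C^\alpha_b(\Rn)$. Then
$\|\Delta_e^3u\|_\infty\le C[\delta u]_\alpha|e|^\alpha/h(|e|)$, with $C$ independent of $\alpha$.
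\end{lemma}

\begin{proof}
Since $h$ is bounded, $B=\sup_eh(|e|)|e|^{-\alpha}\|\Delta_e^3u\|_\infty$ is finite. Lemma \ref{lem:M2}, applied to $\Delta_e^4u$ with $d=\infty$ and $r=\ell|e|$, $\ell\ge1$, gives
\[
\|\Delta_e^4u\|_\infty\le C\ell^{-1}\|\Delta_e^3u\|_\infty+C\ell^2[\delta u]_\alpha|e|^\alpha/h(|e|).
\]
The identity $(T+1)^3-8=(T-1)(T^2+4T+7)$ for the translation $T$ by $e$ gives Marchaud's inequality $8\|\Delta_e^3u\|_\infty\le\|\Delta_{2e}^3u\|_\infty+12\|\Delta_e^4u\|_\infty$. By \eqref{h}, we obtain $B\le(2^{\alpha-1}+C/\ell)B+C\ell^2[\delta u]_\alpha$. Take $\ell$ large.
\end{proof}

\section{A global estimate}\label{sec:glob}

The following proposition takes the place of the Liouville theorem. Since $k$ is bounded in it, all operators act pointwise. The point is that the constants do not depend on $k$.

\begin{proposition}\label{prop:glob}
There is a universal $\alpha\in(0,1/2]$ such that the following holds. If $k$ is bounded, $F$ is concave and elliptic, and $u\in C_b^\alpha(\Rn)$ solves \eqref{eq} in $\Rn$, then $[\delta u]_\alpha\le C[F]_\alpha$.
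\end{proposition}

\begin{proof}
We choose universal constants in the order $\eps,\kappa,R_1,\alpha,\tau,\eta$. The constants $C$ in this proof depend on none of them. The first three are fixed below. We then take $\alpha\le1/2$ with $R_1^\alpha\le1+\eps$, and put $\tau=\eps^{1/\alpha}$ and $\eta=\tau^2R_1^{-2}\le\eps$.

Let $U=\delta u$ and $P(x,x')=\|(U(x)-U(x'))_+\|$. The number $\Theta=\sup P(x,x')/|x-x'|^\alpha$ is finite, and $[U]_\alpha\le2\Theta$. Suppose that $\Theta>[F]_\alpha/\eta$. After rescaling and multiplying by a constant,
\[
\Theta=1,\qquad[F]_\alpha\le\eta,\qquad P(x_1,x_0)\ge1-\eps,\qquad x_0=0,\quad|x_1|=1.
\]
For bounded even $b$, put $L_bu=\int\delta u(\cdot,y)b(y)k(y)\,dy$. Let $b_1$ be the indicator function of $\{y:\delta u(x_1,y)>\delta u(x_0,y)\}$, and let $b_0=1-b_1$.

\emph{Step 1.} We claim that for each $R\in[2/\eps,R_1]$ there are $v_0,v_1\in C_b(\Rn)$ with
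\begin{equation}\label{vi}
\|v_i\|_\infty\le C,\qquad M^+v_i\ge-Ch_0(R)\ \text{ in }\Rn,\qquad \operatorname*{osc}_{B_{\eps R}}(L_{b_i}u-v_i)\le C\eps .
\end{equation}
Let $z=u-S_Ru$. Since $R^\alpha\le2$, the bound $[U]_\alpha\le2$, Lemma \ref{lem:third} and \eqref{S} give
\begin{equation}\label{z}
\sup\|\delta z\|+[\delta z]_\alpha\le C,\qquad\sup\|D^jS_RU\|\le CR^{-j}\ \ (j=1,2),\qquad\|z\|_\infty\le C/h(R).
\end{equation}
Fix $i$ and let $b=b_i\chi_{B_R}$. The operator $e^{sL_b}$ is convolution with a symmetric probability measure $\mu_s$, and $\int|y|^2d\mu_s=2s\int|y|^2bk\le2sR^2h_0(R)$. Put $t=\tau^2/(2R^2h_0(R))$ and
\[
v_i=\frac{\mu_t*z-z}{t}=\frac1t\int_0^t\mu_s*L_bz\,ds .
\]
For $s\le t$ we have $\int|y|^2d\mu_s\le\tau^2$, and so $\int|y|^\alpha d\mu_s\le\eps$. Hence $\|v_i\|_\infty\le C$ and $\|v_i-L_bz\|_\infty\le C\eps$.

By ellipticity and Jensen's inequality,
\[
\M^+(\mu_t*U(x)-U(x))\ge F(x,\mu_t*U(x))\ge\int F(x,U(x-y))\,d\mu_t(y)\ge-\eta .
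\]
By \eqref{z} and the symmetry of $\mu_t$, we have $\|\mu_t*S_RU-S_RU\|\le C\tau^2R^{-2}$. Thus $M^+v_i\ge-(\eta+C\tau^2R^{-2})/t\ge-Ch_0(R)$.

For the oscillation, write
\[
L_{b_i}u-v_i=(L_bz-v_i)+L_{b_i}S_Ru+L_{b_i-b}z .
\]
The first two terms oscillate by at most $C\eps$ in $B_{\eps R}$. Let $|e|\le2\eps R$. We have $|F(x,U(x+e))-F(x,U(x))|\le\eta|e|^\alpha$, so \eqref{z} gives $M^+\Delta_ez\ge-C\eps$ and $M^-\Delta_ez\le C\eps$. Also $\|(\Delta_ez)*\zeta_R\|_\infty\le C\eps/h(R)$. Lemma \ref{lem:M2} yields $\|\Delta_ez\|_\infty\le C\eps/h(R)$. Since $b_i-b$ vanishes in $B_R$, we get $|\Delta_eL_{b_i-b}z|\le C\eps$. This proves \eqref{vi}.

\emph{Step 2.} We find $R\in[2/\eps,R_1]$ and $r\in[2,\eps R]$ such that
\begin{equation}\label{submean}
v_i(x_i)\le(v_i*\zeta_r)(0)+C\eps\qquad\text{for }i=0,1 .
\end{equation}

Suppose first that $\sigma(R)\le\kappa$ for some $R\in[2/\eps,R_1]$, and let $r=\eps R$. Then $\|L_b\zeta_r\|_{L^1}\le C\eps^{-2}h_0(R)$, so
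\[
\|v_i*\zeta_r\|_\infty\le\|z*L_b\zeta_r\|_\infty\le C\eps^{-2}\kappa .
\]
Lemma \ref{lem:M} and \eqref{vi} give $\sup v_i\le C\eps^{-2}\kappa+C\eps+CC_\eps\kappa$. We fix $\kappa$ small in terms of $\eps$, and \eqref{submean} follows.

Suppose now that $\sigma>\kappa$ on $[2/\eps,R_1]$. Let $r_j=2\eps^{-1}J^j$ for $0\le j\le J$, where $J\ge2N$ is an integer to be chosen in terms of $\eps$ and $\kappa$. This defines $R_1:=r_J/\eps$, and we take $R=R_1$. Note that $h(r_{j+1})\le J^{-\kappa}h(r_j)$.

The numbers $m_{i,j}=\sup_{B_{r_j}}v_i$ are bounded and nondecreasing in $j$. So there is $j<J$ with $m_{i,j+1}-m_{i,j}\le C/J$ for both $i$. Let $r=r_j$ and $w=(m_{i,j+1}-v_i)_+$. The truncation is active only outside $B_{r_{j+1}}$. Hence
\[
M^-w\le Ch(r_{j+1})\le CJ^{-\kappa}h(r)\ \text{ in }B_{Nr},\qquad\inf_{B_r}w\le C/J,\qquad 0\le w\le C.
\]
By Theorem \ref{thm:WH}, $(w*\zeta_r)(0)\le\eps$ if $J$ is large. Since $v_i(x_i)\le m_{i,j+1}$, we again obtain \eqref{submean}.

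\emph{Step 3.} By \eqref{vi}, inequality \eqref{submean} also holds with $L_{b_i}u$ in place of $v_i$. We add the two inequalities and use $L_{b_1}u(x_1)+L_{b_0}u(0)=L_1u(0)+P(x_1,0)$. This gives
\[
1-\eps\le\int(L_1u(x)-L_1u(0))\zeta_r(x)\,dx+C\eps=\int(P(x,0)-P(0,x))\zeta_r(x)\,dx+C\eps .
\]
For $x\in B_r$ we have $P(x,0)\le1+\eps$, and
\[
\lambda P(x,0)-\Lambda P(0,x)\le F(x,U(x))-F(x,U(0))\le2\eta .
\]
Therefore $1\le1-\lambda/\Lambda+C\eps$, which is false for a small universal $\eps$.
\end{proof}

From now on $\alpha$ is this exponent, and $\bar\alpha=\alpha/2$. We next construct smooth comparison functions for a general $k$.

\begin{proposition}\label{prop:model}
Let $F$ be concave and elliptic on $\Rn\times X$, with $[F]_\alpha<\infty$ and $F(\cdot,0)$ bounded. For all $\mu,\eps>0$ and $e\ne0$ there is $p\in C_b^\infty(\Rn)$ with
\[
\|F(\cdot,\delta p)-\mu p\|_\infty\le\eps,\qquad\mu\|p\|_\infty\le\|F(\cdot,0)\|_\infty,\qquad\|\Delta_e^3p\|_\infty\le C[F]_\alpha\frac{|e|^\alpha}{h(|e|)}.
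\]
\end{proposition}

\begin{proof}
Let $k^j=\min\{k,j\}$, with scale function $h^j$. The operator $F_j(x,g)=F(x,gk^j/k)$ is concave and elliptic with respect to $k^j$. For $0<t<(\mu+2\Lambda\int k^j)^{-1}$, the map
\[
Tw=w+t\big(F_j(\cdot,\delta w)-\mu w\big)
\]
on $C_b(\Rn)$ preserves order and satisfies $T(w+a)=Tw+(1-t\mu)a$ for constants $a$. It is therefore a contraction with factor $1-t\mu$. It also preserves the closed set defined by $\mu\|w\|_\infty\le\|F(\cdot,0)\|_\infty$ and $\mu[w]_\alpha\le[F]_\alpha$. Let $w_j$ be its fixed point.

Proposition \ref{prop:glob}, applied to $F_j(x,g)-\mu w_j(x)$, gives $[\delta w_j]_\alpha\le C[F]_\alpha$ in the norm of $L^1(k^j)$. By Lemma \ref{lem:third}, $\|\Delta_e^3w_j\|_\infty\le C[F]_\alpha|e|^\alpha/h^j(|e|)$. For $p=w_j*\zeta_s$ we have
\[
|F(x,\delta p)-\mu p|\le C[F]_\alpha s^\alpha+C_s\int\min\{1,|y|^2\}(k-k^j)\,dy,
\]
where $C_s$ does not depend on $j$. Take $s$ small, and then $j$ so large that the last term is small and $h^j(|e|)\ge h(|e|)/2$.
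\end{proof}

\section{Evans--Krylov type estimates}\label{sec:EK}

We pass from large scales to small ones. In the next two lemmas $u$, $F$ and $\psi$ are as in Theorem \ref{thm:EK}, $h(1)[u]_\psi+[F]_\psi\le1$, and for some $A\ge0$ and $r>0$
\begin{equation}\label{H}
|\Delta_e^3u(x)|\le A\frac{\psi(t)}{h(t)}\qquad\text{for all }x\in B_{1/2},\ t\ge r,\ |e|\le t .
\end{equation}
We write $a=(A+1)\psi(r)$.

\begin{lemma}\label{lem:dec}
Let $r\le1/100$, $w=S_ru$ and $z=u-w$. Then
\begin{enumerate}
\item[(i)] $|z|\le Ca/h(r)$ in $B_{1/3}$, and $|z|\le C\psi(r)/h(1)$ in $\Rn$;
\item[(ii)] $|D^3w|\le Car^{-3}/h(r)$ in $B_{1/3}$;
\item[(iii)] $\|\delta w(x)-\delta w(x')\|\le Ca(|x-x'|/r)^\alpha$ for $x,x'\in\overline{B_{1/8}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{S} and $[u]_\psi\le1/h(1)$. Let $t_j=2^jr$, and choose $m$ with $t_m\in(1/200,1/100]$. Write $w=\sum_{j=0}^mw_j$, where $w_j=(S_{t_j}-S_{2t_j})u$ for $j<m$ and $w_m=S_{t_m}u$. In $B_{1/3}$,
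\[
|D^iw_j|\le C(A+1)t_j^{-i}\psi(t_j)/h(t_j).
\]
For $j<m$ and $0\le i\le3$ this is \eqref{S}. For $j=m$ and $1\le i\le3$ it follows from $[u]_\psi\le1/h(1)$. Since $\psi(t_j)\le2^{j\alpha/2}\psi(r)$ and $h(t_j)\ge4^{-j}h(r)$, summation gives (ii).

The same bounds give
\[
\int_{B_{1/8}}|\delta w_j(x,y)-\delta w_j(x',y)|k\,dy\le C(A+1)\psi(t_j)\min\Big\{1,\frac{|x-x'|}{t_j}\Big\}\le Ca2^{-j\alpha/2}\Big(\frac{|x-x'|}{r}\Big)^\alpha,
\]
which is summable in $j$. For $|y|\ge1/8$ we use $[w]_\alpha\le C\psi(r)r^{-\alpha}/h(1)$ and $\int_{|y|\ge1/8}k\le Ch(1)$. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:step}
There is a universal $\theta\in(0,1)$ such that
\[
|\Delta_e^3u(0)|\le\Big(\frac A8+C\Big)\frac{\psi(\theta r)}{h(\theta r)}\qquad\text{for }|e|\le\theta r .
\]
\end{lemma}

\begin{proof}
We will choose $\theta$ and then $\omega_0\le1/100$, both universal. Let $\omega=(h(1)/h(r))^{1/2}$. If $\omega\ge\omega_0$, then
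\[
|\Delta_e^3u(0)|\le4\psi(\theta r)/h(1)\le4(\theta\omega_0)^{-2}\psi(\theta r)/h(\theta r),
\]
and we are done. So let $\omega<\omega_0$. Then $r\le\omega$ by \eqref{h}, and Lemma \ref{lem:dec} applies. Put $a'=\psi(r)+\omega a$. In Steps 1--3, $C$ does not depend on $\theta$ or $\omega_0$.

\emph{Step 1: an equation for the remainder.} Let $\bar z=\chi z$, where $\chi\in C_c(B_{1/3};[0,1])$ equals $1$ in $B_{1/4}$. Then $\|\bar z\|_\infty\le Ca/h(r)$, and $\|\delta(z-\bar z)\|\le C\psi(r)$ in $B_{1/8}$. Let $\bar x$ be the point of $\overline{B_{1/8}}$ nearest to $x$, and define
\[
G(x,g)=\int F\big(\bar x-y,\,g+\delta w(\bar x)\big)\zeta_r(y)\,dy .
\]
This operator is concave and elliptic on $\Rn\times X$. By Lemma \ref{lem:dec} and $[F]_\psi\le1$,
\begin{equation}\label{G}
[G]_\alpha\le Car^{-\alpha},\qquad|G(x,\delta\bar z)|\le C\psi(r)\ \text{ in }B_{1/8},
\end{equation}
the latter in the viscosity sense.

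We also have $\|G(\cdot,0)\|_\infty\le Ca$. Indeed, if $B_r(x')\subset B_{1/8}$, then $\bar z-3\|\bar z\|_\infty\phi_0((\cdot-x')/r)$ has a global maximum at some $x''\in B_r(x')$. There \eqref{G} and \eqref{test} give $G(x'',0)\ge-Ca$. The upper bound at some point of $B_r(x')$ is similar, and the bound on $[G]_\alpha$ extends both to all points.

\emph{Step 2: a H\"older approximation of $\bar z$.} Let $0<|e'|\le r$ and $v=\Delta_{e'}\bar z$. We freeze $G$ at the center of each ball of radius $|e'|$ centered in $B_{1/10}$, and apply (V2). This gives
\[
M^+v\ge-C\big(\psi(r)+a(|e'|/r)^\alpha\big),\qquad M^-v\le C\big(\psi(r)+a(|e'|/r)^\alpha\big)\qquad\text{in }B_{1/10}.
\]
Moreover, $\|v*\zeta_r\|_\infty\le C(|e'|/r)\|\bar z\|_\infty$. Lemma \ref{lem:M2} with $d=1/50$ shows that
\[
|\bar z(x)-\bar z(x')|\le\frac{C_1}{h(r)}\Big(a\Big(\frac{|x-x'|}{r}\Big)^\alpha+a'\Big)\qquad\text{for }x,x'\in B_{1/16},
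\]
with $C_1$ universal. The case $|x-x'|>r$ follows from the bound on $\|\bar z\|_\infty$. Define
\[
z^\sharp(x)=\min\Big\{\|\bar z\|_\infty,\ \inf_{x'\in B_{1/16}}\Big(\bar z(x')+\frac{C_1a}{h(r)}\Big(\frac{|x-x'|}r\Big)^\alpha\Big)\Big\}.
\]
Then $\|z^\sharp\|_\infty+r^\alpha[z^\sharp]_\alpha\le Ca/h(r)$, and $|z^\sharp-\bar z|\le Ca'/h(r)$ in $B_{1/16}$.

\emph{Step 3: comparison.} Fix $0<|e|\le\theta r$. Apply Proposition \ref{prop:model} to $G(x,g)+h(r)z^\sharp(x)$ with $\mu=h(r)$. We obtain $p\in C_b^\infty(\Rn)$ with
\[
|G(x,\delta p)-h(r)(p-z^\sharp)|\le\psi(r),\qquad\|p\|_\infty\le\frac{Ca}{h(r)},\qquad\|\Delta_e^3p\|_\infty\le\frac{Ca\theta^\alpha}{h(\theta r)} .
\]
Now let $v=\bar z-p$. By \eqref{G} and Step 2,
\[
M^+v\ge h(r)v-Ca',\qquad M^-v\le h(r)v+Ca'\qquad\text{in }B_{1/16}.
\]
If $\sup_{B_{1/32}}v>0$, then $v-2\|v\|_\infty\phi_0(8\,\cdot)$ attains its global maximum at some $x\in B_{1/16}$. At this point
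\[
h(r)\sup_{B_{1/32}}v\le h(r)v(x)\le Ca'+Ch(1)\|v\|_\infty\le Ca'+C\omega^2a\le Ca'.
\]
The same argument applies to $-v$. Hence $|v|\le Ca'/h(r)$ in $B_{1/32}$.

\emph{Step 4.} Since $u=w+p+v$ in $B_{1/4}$, Lemma \ref{lem:dec}(ii) and Step 3 give
\[
h(\theta r)|\Delta_e^3u(0)|\le C\big(\theta a+\theta^\alpha a+\theta^{-2}a'\big).
\]
Using $\psi(r)\le\theta^{-\alpha/2}\psi(\theta r)$, we bound the right-hand side by
\[
C\big((\theta^{\alpha/2}+\theta^{-3}\omega_0)(A+1)+\theta^{-3}\big)\psi(\theta r).
\]
Choose $\theta$, and then $\omega_0$, so that the coefficient of $A$ is at most $1/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EK}]
Let $\N(x)=h(1-|x|)[u]_\psi+[F]_\psi$, which we may assume positive and finite. Set
\[
A(r)=\sup\Big\{\frac{|\Delta_e^3u(x)|\,h(t)}{\N(x)\psi(t)}:\ x\in B_1,\ t\ge r,\ |e|\le t\Big\}.
\]
From $|\Delta_e^3u|\le4[u]_\psi\psi(|e|)$ we get $A(1)\le4$.

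Given $x_0\in B_1$, let $d=1-|x_0|$. Then $\N\le4\N(x_0)$ in $B_{d/2}(x_0)$. We rescale $B_d(x_0)$ to $B_1$ and divide by $\N(x_0)$. For $t\ge\theta r$, condition \eqref{H} then holds with $A=4A(r)$ at the scale $t/(\theta d)$. Lemma \ref{lem:step} gives $A(\theta r)\le A(r)/2+C$. By induction, $A(\theta^j)\le C$ for all $j$, which is \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Dini}]
By rescaling and subdividing segments, it suffices to treat $x=0$, $r=|x'|\le1/100$ and $\N\le1$. By Theorem \ref{thm:EK}, condition \eqref{H} holds at all scales with $A$ universal. Let $w$ and $z$ be as in Lemma \ref{lem:dec}. Part (iii) gives $\|\delta w(0)-\delta w(x')\|\le C\psi(r)$. It remains to show that $\|\delta z\|\le C\D(r)$ in $B_{1/8}$.

By part (i), the regions $r<|y|\le1/8$ and $|y|>1/8$ contribute at most $C\psi(r)$. Let $s_i=2^{-i}r$ and $s_{l+1}<|y|\le s_l$, where $l\ge0$. Write $z=(u-S_{s_l}u)+\sum_{i=1}^l(S_{s_i}-S_{2s_i})u$. Then \eqref{S} gives
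\[
|\delta z(\cdot,y)|\le C\sum_{i=0}^l\frac{|y|^2}{s_i^2}\,\frac{\psi(s_i)}{h(s_i)} .
\]
Integrating against $k$ over $B_r$, we obtain the bound $C\sum_{i\ge0}\psi(s_i)\sigma(s_i)$. This is at most $C\D(r)$, because $\sigma(s)\le4\sigma(t)$ for $t\in[s,2s]$. This proves \eqref{dini} and, by rescaling, the continuity of $\delta u$ in $B_1$.

Finally, $u$ is touched from above on a dense set and from below on a dense set. So (V1) and continuity give the equation at every point.
\end{proof}

We now recover the estimate of \cite{KL}. If $k=c_\varphi|y|^{-n}\varphi(|y|)^{-1}$ and $\varphi$ has weak scaling, direct integration gives $h\asymp1/\varphi$, with constants depending on the scaling parameters. A modulus $\psi$ whose indices lie in $(0,\bar\alpha)$ is comparable to $\sup_s\psi(s)\min\{1,(r/s)^{\bar\alpha}\}$, which is admissible in Theorem \ref{thm:EK}. By \eqref{main} and \eqref{S},
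\[
|D^j(S_t-S_{2t})u|\lesssim t^{-j}\varphi(t)\psi(t)\quad\text{in }B_{1/2}\text{ for small }t.
\]
Suppose that the indices of $\varphi\psi$ lie in $(m,m+1)$ with $m\in\{0,1,2\}$. Sum these bounds with $j=m$ over dyadic $t\le r$, and with $j=m+1$ over dyadic $t>r$. It follows that $D^mu$ has modulus of continuity $r^{-m}\varphi(r)\psi(r)$, that is, $u\in C^{\varphi\psi}(\overline{B_{1/2}})$.

\section{Schauder type estimates}\label{sec:Sch}

\begin{proof}[Proof of Theorem \ref{thm:Sch}]
For $m>0$ define
\[
F^m(x,g)=\sup_{\|g'\|\le m}\big(F(x,g')+\M^-(g-g')\big).
\]
This operator is elliptic. It is concave, being a partial supremum of a jointly concave function over a convex set. It equals $F$ when $\|g\|\le m$, and $[F^m]_\psi\le C_0+A_0m$.

Let $Q=\sup_{B_{3/4}}(3/4-|x|)^2\|\delta u(x)\|$, which is finite. Given $x_0\in B_{3/4}$, put $d=(3/4-|x_0|)/2$ and $m=Q/d^2$. Then $F^m(x,\delta u)=0$ in $B_d(x_0)$. For $\eps<1/2$, Theorem \ref{thm:Dini} gives
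\[
\|\delta u(x)-\delta u(x_0)\|\le Cd^{-2}(\N+A_0Q)\D(\eps)\qquad\text{for }x\in B_{\eps d}(x_0).
\]
We average against $\zeta_{\eps d}$ and use $\|\delta(u*\zeta_{\eps d})\|\le C(\eps d)^{-2}h(1)\|u\|_\infty$. Taking the supremum over $x_0$,
\[
Q\le CA_0\D(\eps)Q+C(\D(\eps)+\eps^{-2})\N .
\]
For small $\eps$ the first term is absorbed, so $\|\delta u\|\le m:=C\N$ in $B_{5/8}$, where now $C$ depends also on $A_0$ and $\D$. Apply Theorems \ref{thm:EK} and \ref{thm:Dini} to $F^m$ in the balls $B_{1/8}(x)$ with $x\in B_{1/2}$.
\end{proof}

\section{Counterexamples}\label{sec:ex}

\subsection{Optimality of the rate and the role of monotonicity}

For $t\le1$, let $u=\psi(t)h(t)^{-1}\cos(x_1/t)$. Then $L_1u=-mu$ with $0\le m\le4h(t)$, so $h(1)[u]_\psi+[L_1u]_\psi\le C$. On the other hand, $|\Delta^3_{te_1}u(0)|=c\,\psi(t)/h(t)$ with $c>0$. Thus \eqref{main} is sharp at every scale.

Next let $n=1$ and $\psi\equiv1$. Let $k$ be the uniform probability density on $\{||y|-s|<\eps\}$, which is not monotone, and let $u=\cos(2\pi x/s)$. For $\eps<s/2$ we have $h(s/2)=1$, $h(1)\le4s^2$ and $|\Delta_{s/2}^3u(0)|=8$. Also $\|L_1u\|_\infty\to0$ as $\eps\to0$. So \eqref{main} cannot hold with a universal constant for all symmetric $k$.

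\subsection{Nonconcave equations}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Our solution depends only on $x_1$. Integrating $k$ in the other variables gives a multiple of $|y_1|^{-1-\sigma}$, so all the norms below may be computed with $n=1$. Constants depend on $n,\beta,\sigma$. Let
\[
u_0(t)=t|t|^{\beta-1}\sin\log|t|,\qquad u_0'(t)=|t|^{\beta-1}(\beta\sin\log|t|+\cos\log|t|).
\]
The function $u_0'$ is even, vanishes at $0$, and has $H:=[u_0']_{\beta-1}<\infty$. It is not in $C^\gamma$ near $0$ for any $\gamma>\beta-1$. Fix $T\ge1$ with $T^{\beta-1}\ge4H$. Let $u=\chi u_0$, where $\chi\in C_c^\infty(\mathbb R)$ is even and equals $1$ on $[-2e^{4\pi}T,2e^{4\pi}T]$. Since $u$ is odd, $\delta u(0)=0$.

We claim that there is $\Lambda\ge1$ such that
\begin{equation}\label{cone}
\|g_-\|\le\Lambda\|g_+\|\qquad\text{for }g=\delta u(t)-\delta u(s),\quad s,t\in(-1,1).
\end{equation}
It suffices to prove $\|g_\pm\|\ge c\|g\|$ when $s\neq t$ and $|s|\le|t|=:m$.

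We have $|D^ju(t)|\le C|t|^{\beta-j}$ for $j\le3$. Splitting the integrals at $|y|=|t|/2$ and using $\beta<\sigma$, we find
\begin{equation}\label{up}
\|\delta u(t)\|\le C|t|^{\beta-\sigma},\qquad\|\delta u'(t)\|\le C|t|^{\beta-1-\sigma}\qquad(t\ne0).
\end{equation}
For $|\tau|\le m$ and $y\in[Tm,e^{4\pi}Tm]$, the evenness of $u_0'$ gives
\[
|\delta u'(\tau,y)-2u_0'(y)|\le4Hm^{\beta-1}\le(Tm)^{\beta-1}.
\]
This range of $y$ contains two intervals of length at least $cm$, on which $u_0'\ge(Tm)^{\beta-1}$ and $u_0'\le-(Tm)^{\beta-1}$ respectively. Since $g=\int_s^t\delta u'(\tau)\,d\tau$, we obtain
\begin{equation}\label{low}
\|g_\pm\|\ge c|t-s|m^{\beta-1-\sigma}.
\end{equation}
In particular, $\|(\delta u(s))_\pm\|\ge c|s|^{\beta-\sigma}$ for $0<|s|<1$. There are three cases.
\begin{itemize}
\item If $0<|s|\le\eps m$, with $\eps$ a small constant, then $\|g_\pm\|\ge c|s|^{\beta-\sigma}-Cm^{\beta-\sigma}\ge\frac c2|s|^{\beta-\sigma}$, while $\|g\|\le C|s|^{\beta-\sigma}$.
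\item If $|t-s|\le m/2$, then \eqref{up} gives $\|g\|\le C|t-s|m^{\beta-1-\sigma}$, and we use \eqref{low}.
\item Otherwise $|t-s|>m/2$, and either $s=0$ or $|s|>\eps m$. Then $\|g\|\le Cm^{\beta-\sigma}$, and we use \eqref{low} again.
\end{itemize}
This proves \eqref{cone}.

With $\lambda=1$ and this $\Lambda$, define the Isaacs operator
\[
F(g)=\inf_{|s|<1}\M^+(g-\delta u(s)),\qquad g\in X.
\]
By \eqref{cone}, $\M^+(\delta u(t)-\delta u(s))\ge0$, with equality for $s=t$. Hence $F(\delta u(t))=0$ for all $|t|<1$, and in particular $F(0)=0$. The operator $F$ is finite and elliptic, since it is an infimum of elliptic operators and is finite at $0$. Thus $u$ solves the equation at every point of $B_1$, and therefore in the viscosity sense.
\end{proof}

\appendix
\section{Weak Harnack inequality}

We prove Theorem \ref{thm:WH}. Here constants may depend also on $\kappa$. The measure estimate below combines the sliding paraboloids of \cite{Sav} with the choice of a good scale at each contact point, as in \cite{CS09}. Put $N_0=9\sqrt n$ and $N_1=N_0+3$.

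\begin{lemma}\label{lem:meas}
Let $\sigma(1)\ge\kappa$. If $0\le v\in C_b(\Rn)$, $M^-v\le h(1)$ in $B_{N_1}$ and $\inf_{B_{N_0}}v\le1$, then $|\{v\le C\}\cap B_3|\ge c$.
\end{lemma}

\begin{proof}
Let $\Phi(x)=e^{\ell(N_1^2-|x|^2)}$, with $\ell\ge1$ to be chosen. Note that $\Phi\ge1$ in $B_{N_1}$ and $\Phi\le1$ outside. For $p\in B_1$, consider $v-\Phi+|\cdot-p|^2$. Its infimum is at most $(N_0+1)^2$, while outside $B_{N_1}$ it is at least $(N_0+2)^2-1$. So it has a global minimum at some $x=x_p\in B_{N_1}$, where $v(x)\le(1+N_1^2)\Phi(x)$. Let $w_p\ge0$ be this function minus its minimum.

For $|y|<1$ we have $\delta v(x,y)=\delta\Phi(x,y)-2|y|^2+w_p(x+y)+w_p(x-y)$. For $|y|\ge1$ we have $\delta v(x,y)\ge-2v(x)$. Since $h(1)\le2h_0(1)/\kappa$, (V1) gives
\begin{equation}\label{contact}
2\lambda\int_{B_1}w_p(x+y)k(y)\,dy+\M^-(\chi_{B_1}\delta\Phi(x))\le C\Phi(x)h_0(1),
\end{equation}
with $C$ independent of $\ell$. Moreover,
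\[
\frac{\delta\Phi(x,y)}{2\Phi(x)}=e^{-\ell|y|^2}\cosh(2\ell x\cdot y)-1\ge-\ell|y|^2 .
\]
Suppose that $|x|\ge2$, $|y|<1$ and $|x\cdot y|\ge\frac34|x||y|$, and put $s=\ell|y|$. Then $\log\cosh(2\ell x\cdot y)\ge\log\cosh3s\ge2\min\{s,s^2\}$ and $\ell|y|^2\le\min\{s,s^2\}$. So the quotient above is at least $s^2/2$. As $k$ is radial, it follows that
\[
\M^-(\chi_{B_1}\delta\Phi(x))\ge(c\ell^2-C\ell)\Phi(x)h_0(1)\qquad\text{if }|x|\ge2 .
\]
We fix $\ell$ so large that this contradicts \eqref{contact}. Then $x_p\in B_2$, and \eqref{contact} gives
\[
\int_{B_1}w_p(x_p+y)k\,dy\le C\int_{B_1}|y|^2k\,dy .
\]
The function $k\chi_{B_1}$ is a superposition of indicator functions of centered balls. Hence there is $s_p\in(0,1]$ with
\begin{equation}\label{good}
\fint_{B_{s_p}(x_p)}w_p\le Cs_p^2 .
\end{equation}
Since $v\le w_p+C$, we have $v\le C$ on at least half of $B_{s_p/10}(x_p)$.

Suppose that $x_{p'}\in B_{s_p/2}(x_p)$. The function $w_p-w_{p'}$ is affine with gradient $2(p'-p)$. It is nonnegative at $x_{p'}$ and bounded above by $w_p$. Averaging its positive part and using \eqref{good}, we get $|p-p'|\le Cs_p$.

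By Vitali's lemma, there are disjoint balls $B_{s_{p_i}/10}(x_{p_i})\subset B_3$ whose fivefold dilates contain every $x_p$. The balls $B_{Cs_{p_i}}(p_i)$ then cover $B_1$. Therefore $c\le\sum_is_{p_i}^n\le C|\{v\le C\}\cap B_3|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WH}]
We stop the Calder\'on--Zygmund decomposition at a scale where a single jump suffices. A similar device is used in \cite{ABP} for random walks. Take $N=N_1+3\sqrt n$. We may assume $r=1$, $\inf_{B_1}v\le1$ and $A\le h(1)$. Let
\[
\rho_0=\inf\{\rho\in(0,1]:\sigma\ge\kappa\text{ on }[\rho,1]\}.
\]
If $\rho_0>0$, then $2h_0-\kappa h$ vanishes at $\rho_0$ and is negative at points arbitrarily close on the left. So its left derivative at $\rho_0$ is nonnegative. Since $\rho h_0'=|\partial B_1|\rho^nk-2h_0$ and $\rho h'=-2h_0$, this means that $|\partial B_1|\rho_0^nk(\rho_0-)\ge(2-\kappa)h_0(\rho_0)$. Hence
\begin{equation}\label{kbelow}
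k\ge c\rho_0^{-n}h(\rho_0)\quad\text{in }B_{\rho_0}.
\end{equation}

Divide $Q_0=(-3,3)^n$ dyadically, so that cubes of generation $j$ have side $6\cdot2^{-j}$. If $\rho_0>0$, let $j_0$ be the first generation with diameter at most $\rho_0/4$, and let $\underline v=\inf_Qv$ on each cube $Q$ of that generation. If $\rho_0=0$, let $j_0=\infty$ and $\underline v=v$. By the definition of $\rho_0$ and \eqref{kbelow}, $\sigma(2^{-j})\ge c$ for all $j\le j_0$.

Let $Q$ have generation $j\le j_0$, and let $\widetilde Q$ be its predecessor (with $\widetilde Q_0=Q_0$). Lemma \ref{lem:meas}, rescaled by $2^{-j}$ about the center of $Q$, gives constants $K>1$ and $c_0\in(0,1)$ such that
\[
\inf_{\widetilde Q}v\le t,\quad t\ge1\qquad\Longrightarrow\qquad|\{v\le Kt\}\cap Q|\ge c_0|Q| .
\]
Put $E_i=\{\underline v>K^i\}\cap Q_0$. As $\underline v\le v$, we have $|E_1|\le(1-c_0)|Q_0|$. Moreover, if a dyadic cube $Q$ satisfies $|E_{i+1}\cap Q|>(1-c_0)|Q|$, then $\widetilde Q\subset E_i$. For generations $j\le j_0$ this is the implication above. For later generations it holds because $\underline v$ is constant on $\widetilde Q$. The Calder\'on--Zygmund lemma \cite[Lemma 4.2]{CC} says that these two properties imply $|E_{i+1}|\le(1-c_0)|E_i|$. Consequently $\int_{Q_0}\underline v^\gamma\le C$ for a small $\gamma\in(0,1)$.

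If $\rho_0=0$, the proof is complete. Otherwise let $Q$ have generation $j_0$, and apply Lemma \ref{lem:jump} with $\rho=\rho_0/4$ about its center. The resulting point $x$ satisfies $Q\subset B_{3\rho}(x)$. By \eqref{kbelow} and $A\le h(\rho_0)$, we get $\fint_Qv\le C(1+\inf_Qv)$. Jensen's inequality gives $\int_Qv^\gamma\le C\int_Q(1+\underline v^\gamma)$, and we sum over $Q$.
\end{proof}

\end{document}
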